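\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\FF}{\mathbb F}

\begin{document}

\title[Polynomial Ramsey numbers of hypergraphs]{Polynomial Ramsey numbers of hypergraphs and the multicolor Erd\H{o}s--Hajnal conjecture}
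\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hypergraph, Ramsey number, Erd\H{o}s--Hajnal conjecture, palette}

\begin{abstract}
For $k\ge3$, the Ramsey number $r(H,K_n^{(k)})$ of a $k$-graph $H$ is the least $N$ such that every $H$-free $k$-graph on $N$ vertices has an independent set of size $n$. We prove that it is polynomial in $n$ if and only if $H$ is contained in an iterated blow-up of an edge. For $k=3$, this confirms a conjecture of Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu. The lower bound comes from a union of many overlapping \emph{product palettes}.

The construction also applies to directed and edge-colored structures. It confirms a conjecture of He and Nie on Erd\H{o}s--Rogers functions, and it disproves the multicolor Erd\H{o}s--Hajnal conjecture for every number of colors greater than two. Finally, it gives oriented graphs on $N$ vertices with no directed triangle and no acyclic set of size $\exp((\log N)^{2/3+o(1)})$, which disproves a conjecture of Harutyunyan and McDiarmid.
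\end{abstract}

\maketitle

\section{Introduction}

The edges of a \emph{$k$-graph} are $k$-element subsets of its vertex set, and a set of vertices is \emph{independent} if it contains no edge. Given a $k$-graph $H$, the \emph{off-diagonal Ramsey number} $r(H,K_n^{(k)})$ is the least $N$ such that every $k$-graph on $N$ vertices contains a copy of $H$ or an independent set of size $n$. Throughout, $H$ is fixed and $n$ tends to infinity.

For $k=2$, this number is always bounded by a polynomial in $n$. For $k\ge3$, the growth rate depends on $H$. In 1972, Erd\H{o}s and Hajnal~\cite{EH72} showed that it is at least exponential for the $3$-graph with four vertices and three edges. They also found a class with polynomial growth. An \emph{iterated blow-up of an edge} is obtained by splitting the vertices into $k$ parts, taking all $k$-sets that meet every part, and repeating this inside each part. Its subgraphs are called \emph{iterated $k$-partite}, and $r(H,K_n^{(k)})=n^{O(1)}$ for every such $H$. Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu conjectured that there are no other examples.

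\begin{conjecture}[\cite{CFGHMSVY}]\label{conj:poly}
For a $3$-graph $H$, the number $r(H,K_n^{(3)})$ is bounded by a polynomial in $n$ if and only if $H$ is iterated tripartite.
\end{conjecture}

Call two edges of a $k$-graph adjacent if they share $k-1$ vertices. The components of this relation are the \emph{tight components}. Conjecture~\ref{conj:poly} was proved in~\cite{CFGHMSVY} for $3$-graphs with at most two tight components, with the lower bound $\exp(\Omega(\log^2n))$. Superpolynomial growth is also known when $H$ has more edges than any iterated $k$-partite $k$-graph of the same order, by Mubayi and Razborov~\cite{MR} for $k\ge4$ and by Ascoli, He and Yu~\cite{AHY} for $k=3$. It is known for certain large linear $3$-graphs as well~\cite{CFGHMSV} but, to our knowledge, not for the Fano plane. An exponential bound cannot hold in general: He, Nie, Post and Verstra\"ete~\cite{HNPV} found a $3$-graph with $r(H,K_n^{(3)})=n^{\Theta(\log n)}$.

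\subsection{Related problems on sets of polynomial size}

For $k$-graphs $F$ and $H$, the \emph{Erd\H{o}s--Rogers function} $f_{F,H}(N)$ is the largest $n$ such that every $H$-free $k$-graph on $N$ vertices has $n$ vertices spanning no copy of $F$. He and Nie proposed the following extension of Conjecture~\ref{conj:poly}; see Definition~\ref{def:iterated} for iterated blow-ups of $F$.

\begin{conjecture}[\cite{HN}]\label{conj:HN}
We have $f_{F,H}(N)=N^{\Omega(1)}$ if and only if $H$ is contained in an iterated blow-up of $F$.
\end{conjecture}

A problem of the same kind concerns edge-colored graphs. Let $\chi$ be a coloring of the edges of a complete graph with colors from $[p]$. Erd\H{o}s and Hajnal~\cite{EH89} proved that every $p$-coloring of $K_N$ without a copy of $\chi$ has a set of $\exp(c\sqrt{\log N})$ vertices on which some color is missing. Here a copy must preserve the colors. The multicolor Erd\H{o}s--Hajnal conjecture asks for a polynomial bound; see~\cite{FGP,ARW} for this formulation.

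\begin{conjecture}\label{conj:EH}
For every $p\ge2$ and every such $\chi$, there is $c>0$ such that every $p$-coloring of $K_N$ without a copy of $\chi$ has a set of at least $N^c$ vertices on which some color is missing.
\end{conjecture}

The case $p=2$ is the Erd\H{o}s--Hajnal conjecture on induced subgraphs. Fox, Grinshpun and Pach~\cite{FGP} settled the rainbow triangle for $p=3$. Axenovich, Riasanovsky and Weber~\cite{ARW} reduced the conjecture to the case in which $\chi$ omits at most one color.

For digraphs, Harutyunyan and McDiarmid made the following conjecture. It is recorded in~\cite{HLNT}, where it is noted to be open even for the directed triangle.

\begin{conjecture}\label{conj:HM}
For every oriented graph $H$, there is $c>0$ such that every oriented graph on $N$ vertices that does not contain $H$ as a subgraph has an acyclic set of at least $N^c$ vertices.
\end{conjecture}

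\subsection{Our results}

Our first theorem proves Conjecture~\ref{conj:poly} and its analogue in every higher uniformity.

\begin{theorem}\label{thm:ramsey}
Let $k\ge3$ and $s\ge2$. Let $H$ be a $k$-graph with at most $s$ tight components that is not iterated $k$-partite. Then there is $c>0$ such that, for all large $n$,
\[
r(H,K_n^{(k)})\ge
\begin{cases}
\exp\bigl(c(\log n)^{\frac{s}{s-1}}\bigr)&\text{if }k=3,\\[1ex]
\exp\bigl(c(\log n)^{\frac{s}{s-1}}(\log\log n)^{-\frac1{s-1}}\bigr)&\text{if }k\ge4.
\end{cases}
\]
Consequently, a $k$-graph has polynomial off-diagonal Ramsey numbers if and only if it is iterated $k$-partite.
\end{theorem}

For $k=3$ and $s=2$, this recovers the bound of~\cite{CFGHMSVY}. For the Fano plane, it gives $\exp(\Omega(\log^{7/6}n))$.

To treat all four conjectures together, we allow edges to be ordered and labeled.

\begin{definition}
Fix $k\ge2$ and a finite set $\Lambda$ of labels. A \emph{$k$-system} $G$ consists of a finite set $V(G)$ and a set $E(G)$ of \emph{edges} $(a;v_1,\dots,v_k)$, where $a\in\Lambda$ and $v_1,\dots,v_k\in V(G)$ are distinct. It is \emph{symmetric} if $E(G)$ is closed under permuting $v_1,\dots,v_k$. A map $\varphi$ defined on $V(G)$ sends this edge to $(a;\varphi(v_1),\dots,\varphi(v_k))$. A \emph{homomorphism} is a map that sends edges to edges, and a \emph{copy} is given by an injective homomorphism.
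\end{definition}

Thus $k$-graphs are symmetric $k$-systems with one label, and digraphs are $2$-systems with one label.

\begin{definition}\label{def:iterated}
The \emph{iterated blow-up} $F^{[D]}$ of a $k$-system $F$ has as vertices the words of length $D$ over $V(F)$. A tuple $(a;x_1,\dots,x_k)$ is an edge if the words are not all equal and $(a;x_1(j),\dots,x_k(j))\in E(F)$, where $j$ is the first position at which they do not all agree. A $k$-system $H$ is \emph{$F$-iterated} if some $F^{[D]}$ contains a copy of $H$.
\end{definition}

For $s\ge2$, write
\[
\Psi_s(N):=(\log N)^{1-1/s}(\log\log N)^{1/s},
\]
so that $\exp(C\Psi_s(N))=N^{o(1)}$ for every constant $C$. Our main theorem is the following dichotomy.

\begin{theorem}\label{thm:main}
Let $F$ be a $k$-system with at least one edge.
\begin{enumerate}
\item\label{main:i} For every $F$-iterated $H$, there is $c>0$ such that, for large $N$, every $H$-free $k$-system on $N$ vertices has a set of at least $N^c$ vertices spanning no copy of $F$.
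\item\label{main:ii} For every $s\ge2$, there is $C$ such that the following holds for large $N$. There is a $k$-system $G$ on $N$ vertices in which every subsystem with at most $s$ edges is $F$-iterated, and every set of at least $\exp(C\Psi_s(N))$ vertices spans a copy of $F$. If $F$ is symmetric, then so is $G$.
\end{enumerate}
\end{theorem}

Part~\ref{main:i} follows from a known substitution argument~\cite{EH72,APS,HN}, which we include for completeness. The new content is part~\ref{main:ii}. If $H$ is not $F$-iterated and $s\ge|E(H)|$, then $G$ is $H$-free. Hence Conjecture~\ref{conj:HN} is true.

The other two conjectures are false. Call an edge-coloring of a complete graph \emph{separable} if every set of at least two vertices can be partitioned into two nonempty parts so that all edges between the parts have the same color. We determine exactly when Conjecture~\ref{conj:EH} holds for a pattern that omits a color.

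\begin{theorem}\label{thm:EH}
Let $p\ge3$, and let $\chi$ be a coloring of the $s$ edges of a complete graph with colors from $[p-1]$. If $\chi$ is separable, then Conjecture~\ref{conj:EH} holds for $p$ and $\chi$. Otherwise there is $C$ such that, for large $N$, some $p$-coloring of $K_N$ has no copy of $\chi$ and uses all $p$ colors on every set of at least $\exp(C\Psi_s(N))$ vertices.
\end{theorem}

The coloring of $K_4$ whose two color classes are paths with three edges is not separable. So Conjecture~\ref{conj:EH} fails for every $p\ge3$, for this pattern and for every pattern containing it. For $p\ge4$, it fails already for the rainbow triangle. Our method does not decide the case $p=2$.

\begin{theorem}\label{thm:digraph}
For every $s\ge3$, there is $C$ such that, for large $N$, some oriented graph on $N$ vertices has no directed cycle of length at most $s$ and no acyclic set of size at least $\exp(C\Psi_s(N))$. Consequently, Conjecture~\ref{conj:HM} holds for $H$ if and only if $H$ is acyclic.
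\end{theorem}

Our approach resembles the palette framework that Lin, Sun, Wang and Zhou~\cite{LSWZ} developed for uniform Tur\'an densities, following~\cite{Lam,KKLT}. There one colors the $(k-1)$-sets at random and keeps the $k$-sets whose color patterns are admissible. Excluding a subgraph becomes a homomorphism problem, and a product of palettes expresses colorability by all factors at once. However, such a palette with even one admissible pattern colors every linear $k$-graph, so it cannot exclude the Fano plane. Our palettes place the colors on the vertices. The resulting structures are not uniformly dense, but it is enough that a set containing a $\delta$-fraction of the colors has density at least a very small power of $\delta$.

To achieve this, we take one copy of a base palette for each $s$-subset $I$ of $[t]$. An edge of \emph{type} $i\in[t]$ must be admissible in the product of the copies with $I\ni i$. Any $s$ edges are then admissible in a common copy, which controls the small subsystems. On the other hand, each type uses only an $s/t$-fraction of the copies, which multiplies the exponent of $\delta$ by $s/t$. The main step is to bound that exponent, for a product palette, independently of the number of factors. Finally, a palette on the $(k-1)$-sets, of the kind used in~\cite{LSWZ}, makes the type constant on each tight component.

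The use of overlapping products was suggested by the constructions of unambiguous DNFs for the Alon--Saks--Seymour problem~\cite{Goos,BBGJK,Pab}, in which every two terms must share a variable.

\subsection{Notation}

We write $[m]=\{1,\dots,m\}$, and $\binom Vk$ for the family of $k$-subsets of $V$. Logarithms are natural. For a subset $A$ of a finite set that is clear from the context, $\mu(A)$ denotes its density in that set. Means and $L^2$-norms of functions are taken with respect to the uniform probability measure.

\subsection{Organization}

Section~\ref{sec:reduce} derives Theorem~\ref{thm:main} from a lemma on product palettes. Section~\ref{sec:triples} gives a short proof of a sharper form of that lemma when $F$ is a single triple, which is the case needed for Conjecture~\ref{conj:poly}. Section~\ref{sec:general} proves the lemma in general. Theorems~\ref{thm:ramsey}, \ref{thm:EH} and~\ref{thm:digraph} are proved in Section~\ref{sec:applications}. Section~\ref{sec:remarks} shows that the dependence of the exponent on $s$ has the right form.

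\section{Reducing Ramsey bounds to product palettes}\label{sec:reduce}

In this section, $F$ is a $k$-system on $[f]$ with at least one edge.

\subsection{Iterated systems}

We begin with a criterion for being $F$-iterated. Let $H$ and $B$ be $k$-systems. A map $\psi:V(H)\to V(B)$ \emph{collapses} an edge if it is constant on the vertices of that edge. It \emph{splits} a set $E'\subseteq E(H)$ \emph{over $B$} if every edge in $E'$ is either collapsed or sent to an edge of $B$, and at least one is sent to an edge of $B$.

\begin{lemma}\label{lem:split}
\leavevmode
\begin{enumerate}
\item\label{split:i} If $H$ has a homomorphism to $B^{[D]}$, then every nonempty $E'\subseteq E(H)$ can be split over $B$.
\item\label{split:ii} $H$ is $F$-iterated if and only if every nonempty $E'\subseteq E(H)$ can be split over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{split:i}, the homomorphism assigns a word to each vertex. Let $j$ be the first position at which the words of some edge in $E'$ do not all agree. The map sending each vertex to the $j$th letter of its word splits $E'$.

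One direction of~\ref{split:ii} follows from~\ref{split:i}. For the other, let $E_1=E(H)$. As long as $E_j\ne\emptyset$, choose $\psi_j$ splitting $E_j$ over $F$, and let $E_{j+1}\subsetneq E_j$ consist of the edges of $E_j$ that $\psi_j$ collapses. Then $v\mapsto\psi_1(v)\psi_2(v)\cdots$ is a homomorphism to an iterated blow-up of $F$. Since $f\ge2$, we can append further letters to make it injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:i}]
Call $H$ \emph{forced} if there is a positive integer $C$ with the following property. For every $n\ge2$, a $k$-system on at least $n^C$ vertices in which every $n$-set spans a copy of $F$ contains a copy of $H$. It suffices to show that every $F^{[D]}$ is forced. This is clear for $D=1$.

Suppose that $H_1$ and $H_2$ are forced, with a common constant $C$, and let $v\in V(H_1)$. Replace $v$ by a copy of $H_2$, and replace each edge through $v$ by one edge through each vertex of $H_2$. We claim that the resulting system is forced.

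Let $m=n^C$ and $\nu=|V(H_1)|$. Consider a system on $N\ge m^{\nu+1}$ vertices in which every $n$-set spans $F$. Every $m$-set spans $H_1$, so there are at least $\binom N\nu/\binom m\nu\ge(N/m)^\nu$ embeddings of $H_1$. At least $N/m^\nu\ge m$ of them agree outside $v$. The images of $v$ under these embeddings span a copy of $H_2$, which proves the claim.

Since $F^{[D+1]}$ arises from $F$ by replacing its vertices one at a time by $F^{[D]}$, the result follows by induction.
\end{proof}

\subsection{Palettes and their products}

\begin{definition}
A \emph{palette} $\sP=(\cC,\cT)$ is a $k$-system whose vertices are called \emph{colors} and whose edges are called \emph{admissible tuples}. A $k$-system is \emph{$\sP$-colorable} if it has a homomorphism to $\sP$. Given $\varphi:[N]\to\cC$, let $G(\sP,\varphi)$ be the $k$-system on $[N]$ whose edges are all labeled tuples that $\varphi$ sends into $\cT$.

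The \emph{product} $\sP^M$ has color set $\cC^M$. A labeled tuple is admissible in $\sP^M$ if each of its $M$ coordinate projections is admissible in $\sP$.
\end{definition}

We need one property of palettes to exclude subsystems, and another to produce copies of $F$.

\begin{definition}
Let $\sP=(\cC,\cT)$ be a palette.
\begin{itemize}
\item $\sP$ is \emph{$g$-faithful} if every $\sP$-colorable system with at most $g$ edges is $F$-iterated.
\item An \emph{$F$-box} of $\sP$ consists of pairwise disjoint sets $X_1,\dots,X_f\subseteq\cC$, its \emph{parts}, such that $(a;x_1,\dots,x_k)\in\cT$ whenever $(a;u_1,\dots,u_k)\in E(F)$ and $x_j\in X_{u_j}$ for all $j$.
\item $\sP$ is \emph{$(\delta,d)$-dense} if every $A\subseteq\cC$ with $|A|\ge\delta|\cC|$ contains an $F$-box whose parts all have size at least $d|\cC|$.
\end{itemize}
\end{definition}

The point of the next lemma is that $C$ does not depend on $M$.

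\begin{lemma}[Product lemma]\label{lem:product}
For every $F$ and $g\ge2$, there is $C$ such that the following holds for all integers $M\ge2$ and reals $\ell\ge1$. There is a $g$-faithful palette $\sQ$, symmetric if $F$ is, such that $\sQ^M$ is $(e^{-\ell},d)$-dense, where
\begin{enumerate}
\item\label{prod:i} $d=\exp(-C(\ell+M))$ if $F$ is the $3$-graph with three vertices and one edge;
\item\label{prod:ii} $d=\exp(-C(\ell+M\log M))$ in general.
\end{enumerate}
\end{lemma}

The two parts are proved in Sections~\ref{sec:triples} and~\ref{sec:general}. We first use them to prove the main theorem.

\subsection{Unions of overlapping products}

Let $\sQ$ be a palette with color set $\cC$, and let $t>s\ge2$. Set
\[
\cI=\binom{[t]}s,\qquad \Omega=\cC^{\cI},\qquad M=\binom{t-1}{s-1}.
\]
For $i\in[t]$, let $\pi_i:\Omega\to\cC^M$ be the projection onto the coordinates $I\in\cI$ with $i\in I$. Let $\sP_i$ be the palette with color set $\Omega$ in which a tuple is admissible if its image under $\pi_i$ is admissible in $\sQ^M$.

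Every coordinate is retained by exactly $s$ of these projections. Shearer's inequality~\cite{CGFS} therefore gives $|S|^s\le\prod_i|\pi_i(S)|$ for every $S\subseteq\Omega$. As $s|\cI|=tM$, this is equivalent to
\begin{equation}\label{eq:shearer}
\mu(S)^s\le\prod_{i=1}^t\mu(\pi_i(S)).
\end{equation}

\begin{lemma}\label{lem:union}
Suppose that $\sQ^M$ is $((2N)^{-s/t},d)$-dense. Then every $S\subseteq\Omega$ with $\mu(S)\ge1/N$ contains an $F$-box of some $\sP_i$ whose parts all have size at least $\frac d{2t}|S|$.
\end{lemma}

\begin{proof}
Let $A_i$ be the set of $y\in\cC^M$ such that $S$ has density at least $\mu(S)/(2t)$ in the fiber $\pi_i^{-1}(y)$. At most $|S|/(2t)$ points $x\in S$ satisfy $\pi_i(x)\notin A_i$. Hence
\[
S'=\{x\in S:\pi_i(x)\in A_i\text{ for all }i\in[t]\}
\]
has density at least $1/(2N)$. Applying~\eqref{eq:shearer} to $S'$, we find $i$ with $\mu(A_i)\ge(2N)^{-s/t}$.

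So $A_i$ contains an $F$-box $Y_1,\dots,Y_f$ of $\sQ^M$ with $\mu(Y_u)\ge d$ for all $u$. The sets $X_u=S\cap\pi_i^{-1}(Y_u)$ form an $F$-box of $\sP_i$, and $\mu(X_u)\ge d\mu(S)/(2t)$ by the definition of $A_i$.
\end{proof}

Next we color $N$ vertices at random. The argument combines containers, as in~\cite{KW}, with random sampling, as in~\cite{AR}.

\begin{lemma}\label{lem:sample}
Suppose that $\sQ^M$ is $((2N)^{-s/t},d)$-dense, where $0<d\le1$ and $\log N\ge3f$. Let $n=\lfloor 2td^{-1}\log N\rfloor+1$. Then there is $\varphi:[N]\to\Omega$ such that every $n$-subset of $[N]$ spans a copy of $F$ in some $G(\sP_i,\varphi)$.
\end{lemma}

\begin{proof}
We build a rooted tree of subsets of $\Omega$, with root $\Omega$. A node $S$ with $\mu(S)<1/N$ is a leaf. For any other node $S$, fix a box $X_1,\dots,X_f$ given by Lemma~\ref{lem:union}, and let the children of $S$ be $S\setminus X_1,\dots,S\setminus X_f$. Since $(1-d/(2t))^n<1/N$, the tree has depth at most $n$. Thus it has at most $f^n$ leaves.

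Choose $\varphi$ uniformly at random. The probability that some leaf contains the colors of $n$ vertices is at most
\[
f^n\binom NnN^{-n}\le\frac{f^n}{n!}\le\Bigl(\frac{ef}n\Bigr)^n<1.
\]
Fix $\varphi$ for which this does not happen, and let $U$ be an $n$-subset of $[N]$. Choose a deepest node $S$ containing $\varphi(U)$. It is not a leaf, and none of its children contains $\varphi(U)$. Hence $\varphi(U)$ meets every part of the box chosen for $S$. Taking one vertex of $U$ for each part gives the required copy of $F$.
\end{proof}

The following proposition refines Theorem~\ref{thm:main}\ref{main:ii} by recording the types of the edges.

\begin{proposition}\label{prop:types}
For every $F$ and $g,s\ge2$, there is $C$ such that the following holds for large $N$. There are an integer $t$ with $s<t\le\log N$ and $k$-systems $G_1,\dots,G_t$ on $[N]$, symmetric if $F$ is, such that
\begin{enumerate}[label={\upshape(A\arabic*)}]
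\item\label{A1} for every $I\in\binom{[t]}s$, every subsystem of $\bigcup_{i\in I}G_i$ with at most $g$ edges is $F$-iterated;
\item\label{A2} every set of at least $\exp(C\Psi_s(N))$ vertices spans a copy of $F$ in some $G_i$.
\end{enumerate}
If $F$ is a single triple, then $\Psi_s(N)$ may be replaced by $(\log N)^{1-1/s}$.
\end{proposition}

\begin{proof}
Set
\[
t=\Bigl\lceil\Bigl(\frac{\log N}{\log\log N}\Bigr)^{1/s}\Bigr\rceil,\qquad
M=\binom{t-1}{s-1},\qquad \ell=\frac st\log(2N).
\]
Take $\sQ$ and $d$ from Lemma~\ref{lem:product}\ref{prod:ii}, and then $n$ and $\varphi$ from Lemma~\ref{lem:sample}. Let $G_i=G(\sP_i,\varphi)$.

Fix $I\in\binom{[t]}s$. For each $i\in I$, the map sending a vertex $v$ to the $I$-coordinate of $\varphi(v)$ is a homomorphism from $G_i$ to $\sQ$. This map does not depend on $i$, so $\bigcup_{i\in I}G_i$ is $\sQ$-colorable. As $\sQ$ is $g$-faithful, \ref{A1} follows.

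Since $M\le t^{s-1}$, both $\ell$ and $M\log M$ are $O(\Psi_s(N))$. Therefore
\[
\log n=\log(1/d)+O(\log\log N)=O(\Psi_s(N)),
\]
which gives~\ref{A2}. If $F$ is a single triple, take $t=\lceil(\log N)^{1/s}\rceil$ instead and use Lemma~\ref{lem:product}\ref{prod:i}. Then $\ell$ and $M$ are both $O((\log N)^{1-1/s})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main:ii}]
Apply Proposition~\ref{prop:types} with $g=s$, and let $G=G_1\cup\dots\cup G_t$. Any $s$ edges of $G$ lie in $\bigcup_{i\in I}G_i$ for some $I\in\binom{[t]}s$. So \ref{A1} and \ref{A2} give the two required properties.
\end{proof}

\section{Product palettes for a single triple}\label{sec:triples}

In both parts of Lemma~\ref{lem:product}, the colors of $\sQ$ will be the words of length $D$ over an alphabet $Q$. We use the following notation for the color set $(Q^D)^M$ of $\sQ^M$. A \emph{prefix} is a tuple $w=(w_1,\dots,w_M)$ of words over $Q$, each of length at most $D$, and $|w|$ is the sum of their lengths. Its \emph{cylinder} $\langle w\rangle$ consists of all $x\in(Q^D)^M$ such that $x_j$ begins with $w_j$ for every $j$. When a set $A\subseteq(Q^D)^M$ is given, we write
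\[
\alpha(w)=\frac{|A\cap\langle w\rangle|}{|\langle w\rangle|},
\qquad\text{so that}\qquad
\mu(A\cap\langle w\rangle)=\alpha(w)|Q|^{-|w|}.
\]

For a single triple, we use the cap set theorem of Ellenberg and Gijswijt.

\begin{theorem}[\cite{EG}]\label{thm:cap}
A subset of $\FF_3^m$ containing no set $\{x,x+z,x+2z\}$ with $z\ne0$ has size $O(2.756^m)$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:product}\ref{prod:i}]
Identify $V(F)$ with $\FF_3$. By Theorem~\ref{thm:cap}, there is a positive integer $m=O(\ell)$ such that every subset of $\FF_3^m$ of density at least $e^{-\ell}/2$ contains a set $\{x,x+z,x+2z\}$ with $z\ne0$. Let $D$ be the least integer with
\begin{equation}\label{eq:D}
3^m2^M(2/3)^D<1.
\end{equation}
Then $D=O(\ell+M)$. Let $\sQ=F^{[D]}$. This palette is symmetric, and it is $g$-faithful for every $g$ by Lemma~\ref{lem:split}.

For $z\in(\FF_3^D)^M$, let $\lambda_j(z)$ be the number of leading zeros of the word $z_j$. Call $z$ \emph{shallow} if $\sum_j\lambda_j(z)<D$. If $z$ is not shallow, then there are nonnegative integers $b_1,\dots,b_M$ with sum $D$ such that $\lambda_j(z)\ge b_j$ for all $j$. Hence the proportion of vectors that are not shallow is at most
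\[
\binom{D+M-1}{M-1}3^{-D}\le2^M(2/3)^D.
\]
By~\eqref{eq:D}, with positive probability a uniformly random linear map $\FF_3^m\to(\FF_3^D)^M$ sends every nonzero vector to a shallow vector. Such a map is injective, since $0$ is not shallow. So there is an $m$-dimensional subspace $W$ all of whose nonzero vectors are shallow.

Now let $A\subseteq(\FF_3^D)^M$ satisfy $\mu(A)\ge e^{-\ell}$, and set $\beta=e^{-\ell}2^{-D-2M-1}$. Call a prefix $w$ \emph{light} if $|w|\le D+M$ and $\alpha(w)<\beta$. There are at most $\binom{D+2M}M\le2^{D+2M}$ choices for the $M$ word lengths of a light prefix. For each choice, the cylinders with those lengths partition the space. Thus, deleting from $A$ the cylinders of all light prefixes leaves a set $A'$ with
\[
\mu(A')\ge e^{-\ell}-2^{D+2M}\beta=e^{-\ell}/2.
\]
The set $A'$ has density at least $e^{-\ell}/2$ in some coset of $W$. By the choice of $m$, it contains $x,x+z,x+2z$ for some shallow $z$.

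For $u\in\FF_3$, let $w^u$ be the prefix of $x+uz$ whose $j$th word has length $\lambda_j(z)+1\le D$. Then $|w^u|\le D+M$, and $w^u$ is not light because $x+uz\in A'$. Therefore $X_u=A\cap\langle w^u\rangle$ satisfies
\[
\mu(X_u)\ge\beta3^{-D-M}=\exp(-O(\ell+M)).
\]
For each $j$, the words $w^0_j,w^1_j,w^2_j$ agree except in their last letters, which are distinct. Hence $X_0,X_1,X_2$ form an $F$-box of $\sQ^M$.
\end{proof}

\section{More general product palettes}\label{sec:general}

For general $F$, we replace the cap set theorem by expansion. The alphabet will carry many blow-ups of $F$, placed on the blocks of a random incidence structure with no short cycles. Placing blow-ups on the blocks of an incidence structure is a standard device for Erd\H{o}s--Rogers problems; see~\cite{DR}. The density argument follows the use of blockwise-dense distributions by G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ}.

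\subsection{An expanding alphabet}

We use the following form of the matrix Hoeffding inequality. It is obtained by applying~\cite[Theorem~1.3]{Tropp} to the symmetric matrices $\left(\begin{smallmatrix}0&Z_j\\Z_j^{\mathsf T}&0\end{smallmatrix}\right)$.

\begin{lemma}[\cite{Tropp}]\label{lem:hoeffding}
Let $Z_1,\dots,Z_\Delta$ be independent random real $q\times q$ matrices with mean zero and operator norm at most $1$. Then, for every $\varepsilon>0$,
\[
\Pr\Bigl(\Bigl\|\frac1\Delta\sum_{j=1}^\Delta Z_j\Bigr\|\ge\varepsilon\Bigr)\le2q\,e^{-\varepsilon^2\Delta/8}.
\]
\end{lemma}

\begin{lemma}\label{lem:alphabet}
For all $f,g\ge2$, there is $K_0$ such that the following holds for every integer $K\ge K_0$. Let $q=K^{8g+8}$ and $\Delta=K^4$. There are permutations $\sigma_{u,j}$ of $[q]$, for $u\in[f]$ and $j\in[\Delta]$, and a set $R\subseteq[q]$ with $|R|\ge(1-1/K)q$, satisfying the following.
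\begin{enumerate}[label={\upshape(B\arabic*)}]
\item\label{B1} For each $u\in[f]$, the operator $(T_uh)(b)=\frac1\Delta\sum_jh(\sigma_{u,j}(b))$ satisfies $\|T_uh\|_2\le\|h\|_2/K$ for every $h:[q]\to\mathbb R$ with mean zero.
\item\label{B2} Let $\Gamma$ be the bipartite multigraph between $R$ and a separate copy of $[q]$ that has an edge from $b\in R$ to $\sigma_{u,j}(b)$ for each pair $(u,j)$. Then $\Gamma$ has no parallel edges and no cycle of length at most $2g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the permutations independently and uniformly at random. Let $\Pi$ be the $q\times q$ matrix with all entries $1/q$. A uniformly random permutation matrix $P$ has mean $\Pi$ and satisfies $\|P-\Pi\|\le1$. By Lemma~\ref{lem:hoeffding}, property~\ref{B1} fails with probability at most $2fq\,e^{-K^2/8}$.

Consider the multigraph in~\ref{B2} with $[q]$ in place of $R$, and regard two parallel edges as a cycle of length two. A cycle of length $2m\le2g$ is specified by its $2m$ vertices and the permutations supplying its $2m$ edges. There are at most $q^{2m}(f\Delta)^{2m}$ choices. Each prescribes $2m$ values of the permutations, so it occurs with probability at most $(q-2m)^{-2m}\le(2/q)^{2m}$.

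Let $R$ be the set of vertices on the first side that lie on no cycle of length at most $2g$. Then~\ref{B2} holds, and
\[
\mathbb E\bigl[q-|R|\bigr]\le\sum_{m=1}^gm(2f\Delta)^{2m}\le g^2(2f)^{2g}K^{8g}.
\]
By Markov's inequality, $q-|R|>q/K$ with probability $O(K^{-7})$. Both failure probabilities tend to zero as $K\to\infty$.
\end{proof}

\subsection{Proof of the product lemma}

\begin{proof}[Proof of Lemma~\ref{lem:product}\ref{prod:ii}]
Let $V(F)=[f]$. Apply Lemma~\ref{lem:alphabet} with $K=\max\{\lceil K_0\rceil,20fM\}$, and note that $\log q=O(\log M)$. For $b\in R$ and $u\in[f]$, let
\[
V_u(b)=\{\sigma_{u,j}(b):j\in[\Delta]\}.
\]
By~\ref{B2}, the sets $V_1(b),\dots,V_f(b)$ are disjoint and have size $\Delta$.

Define a $k$-system $B$ on $[q]$ as follows. For each $b\in R$ and each $(a;u_1,\dots,u_k)\in E(F)$, include all edges $(a;x_1,\dots,x_k)$ with $x_i\in V_{u_i}(b)$ for every $i$. We say that these edges \emph{come from} $b$. Let
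\[
D=\lfloor\ell\rfloor+1\qquad\text{and}\qquad\sQ=B^{[D]}.
\]
If $F$ is symmetric, then so is $\sQ$.

\begin{claim}\label{claim:faithful}
The palette $\sQ$ is $g$-faithful.
\end{claim}

\begin{proof}
Let $H$ be $\sQ$-colorable with at most $g$ edges, and let $E'\subseteq E(H)$ be nonempty. By Lemma~\ref{lem:split}\ref{split:i}, some $\psi:V(H)\to[q]$ splits $E'$ over $B$. To each edge of $E'$ that is not collapsed, assign an element of $R$ from which its image comes. The set $R'$ of assigned elements satisfies $1\le|R'|\le g$. By~\ref{B2}, the subgraph of $\Gamma$ induced by $R'$ and the copy of $[q]$ is a forest.

Fix $b\in R'$ and delete it from this forest. Each remaining component contains at most one neighbor of $b$. Hence there is a map $\rho:[q]\to[f]$ that is constant on each component and equals $u$ on $V_u(b)$ for every $u$.

The map $\rho\circ\psi$ sends the edges assigned to $b$ to edges of $F$. If an edge is assigned to $b'\ne b$, then its image under $\psi$ lies in the component of $b'$, so $\rho\circ\psi$ collapses it. Edges collapsed by $\psi$ remain collapsed. Thus $\rho\circ\psi$ splits $E'$ over $F$, and $H$ is $F$-iterated by Lemma~\ref{lem:split}\ref{split:ii}.
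\end{proof}

Now let $A\subseteq([q]^D)^M$ satisfy $\mu(A)\ge e^{-\ell}$. Choose a prefix $w$ maximizing $\alpha(w)K^{-|w|}$. Comparing with the empty prefix and using $\alpha(w)\le1$, we obtain
\begin{equation}\label{eq:w}
\alpha(w)\ge e^{-\ell}\qquad\text{and}\qquad K^{|w|}\le e^\ell.
\end{equation}
In particular, $|w|\le\ell<D$, so each word of $w$ can be extended by one letter. For $x\in[q]^M$, let $wx=(w_1x_1,\dots,w_Mx_M)$, and define
\[
h(x)=\alpha(wx)/\alpha(w).
\]
Then $h$ is nonnegative and has mean $1$.

\begin{claim}\label{claim:variance}
For every $u\in[f]$, the function $T_u^{\otimes M}h$ on $[q]^M$ has mean $1$ and variance at most $1/(10f)$.
\end{claim}

\begin{proof}
For $J\subseteq[M]$, let $h_J$ be obtained from $h$ by averaging over the coordinates outside $J$. Then $h_J(x)=\alpha(w')/\alpha(w)$, where $w'$ is obtained from $w$ by appending $x_j$ to $w_j$ for each $j\in J$. The maximality of $w$ gives $h_J\le K^{|J|}$. As $h_J$ is nonnegative with mean $1$, it follows that $\|h_J\|_2^2\le K^{|J|}$.

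The space of real functions on $[q]^M$ is the orthogonal sum of spaces $L_J$, for $J\subseteq[M]$. Here $L_J$ is the tensor product whose $j$th factor consists of the mean-zero functions if $j\in J$, and of the constants otherwise. Let $h^{=J}$ be the component of $h$ in $L_J$. Since $h_J=\sum_{J'\subseteq J}h^{=J'}$, we have $\|h^{=J}\|_2^2\le K^{|J|}$.

The operator $T_u$ is an average of permutation matrices, so it fixes the constants and preserves the space of mean-zero functions. Hence $T_u^{\otimes M}$ preserves means and maps each $L_J$ to itself. By~\ref{B1}, its norm on $L_J$ is at most $K^{-|J|}$. Therefore
\[
\|T_u^{\otimes M}h-1\|_2^2\le\sum_{J\ne\emptyset}K^{-2|J|}K^{|J|}
=\Bigl(1+\frac1K\Bigr)^M-1\le e^{1/(20f)}-1\le\frac1{10f}.\qedhere
\]
\end{proof}

Choose $\mathbf b=(b_1,\dots,b_M)\in[q]^M$ uniformly at random. By Claim~\ref{claim:variance} and Chebyshev's inequality, the probability that $(T_u^{\otimes M}h)(\mathbf b)<1/2$ for some $u$ is at most $2/5$. The probability that $\mathbf b\notin R^M$ is at most $M/K\le1/20$. Fix $\mathbf b$ for which neither event occurs.

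The number $(T_u^{\otimes M}h)(\mathbf b)$ is the average of $h$ over $V_u(b_1)\times\dots\times V_u(b_M)$. So this product contains a point $x^u$ with $h(x^u)\ge1/2$. Let $X_u=A\cap\langle wx^u\rangle$. By~\eqref{eq:w} and $q=K^{8g+8}$,
\[
\mu(X_u)\ge\tfrac12\alpha(w)q^{-|w|-M}\ge\tfrac12e^{-(8g+9)\ell}q^{-M}=\exp\bigl(-O(\ell+M\log M)\bigr),
\]
where the implied constant depends only on $f$ and $g$.

The sets $X_u$ are disjoint, since the points $x^u$ are distinct. Let $(a;u_1,\dots,u_k)\in E(F)$, and let $y_i\in X_{u_i}$ for each $i\in[k]$. In coordinate $j$, the words of $y_1,\dots,y_k$ all begin with $w_j$. Their next letters lie in $V_{u_1}(b_j),\dots,V_{u_k}(b_j)$, so they form an edge of $B$ with label $a$. Hence $(a;y_1,\dots,y_k)$ is admissible in $\sQ^M$, and $X_1,\dots,X_f$ form an $F$-box. Together with Claim~\ref{claim:faithful}, this proves the lemma.
\end{proof}

\section{Ramsey numbers, edge-colorings and digraphs}\label{sec:applications}

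We first prove Theorem~\ref{thm:ramsey}. Theorem~\ref{thm:main} already gives superpolynomial growth. To express the exponent through tight components, we intersect our construction with the palette on $(k-1)$-sets that has color set $[t]$ and admits only constant patterns. Random colorings of pairs are also used to control tight components in~\cite{CFGHMSVY}.

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Let $F$ be the $k$-graph with $k$ vertices and one edge. As a symmetric $k$-system, $H$ is not $F$-iterated; let $g$ be the number of edges of this system. Write $\Psi=(\log N)^{1-1/s}$ if $k=3$, and $\Psi=\Psi_s(N)$ otherwise. Let $G_1,\dots,G_t$ be the $k$-graphs given by Proposition~\ref{prop:types}. Then there is an integer $m$ with $\log m=O(\Psi)$ such that every $m$-set contains an edge of some $G_i$.

Color the $(k-1)$-subsets of $[N]$ independently and uniformly with colors from $[t]$. Let $G$ consist of the $k$-sets $e$ for which there is an $i$ such that $e\in E(G_i)$ and all $(k-1)$-subsets of $e$ have color $i$. Two edges of $G$ that share $k-1$ vertices have the same $i$. Hence a copy of $H$ in $G$ would lie in the union of $s$ of the $G_i$, contrary to~\ref{A1}. So $G$ is $H$-free.

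Let $n_1=\lceil2k(mt)^k\log N\rceil$, and fix an $n_1$-set $U$. By double counting, $U$ contains at least $\binom{n_1}k/\binom mk\ge(n_1/m)^k$ edges of $G_1\cup\dots\cup G_t$. Each shares $k-1$ vertices with fewer than $kn_1$ others. We can therefore greedily select at least
\[
\frac{n_1^{k-1}}{km^k}\ge\frac{n_1^2}{km^k}
\]
of them, no two sharing $k-1$ vertices. These belong to $G$ independently, each with probability at least $t^{-k}$. Thus $U$ is independent in $G$ with probability at most
\[
\exp\Bigl(-\frac{n_1^2}{k(mt)^k}\Bigr)\le N^{-2n_1}.
\]
By the union bound, some outcome has no independent $n_1$-set. Since $t\le\log N$, we have $\log n_1\le C'\Psi$ for a constant $C'$.

Given a large $n$, let $N$ be the ceiling of the lower bound in the theorem, with $0<c<1$. Then $\log\log N\le2\log\log n$, and substituting gives $\Psi\le2\sqrt c\,\log n$ in both cases. For $c$ small enough, $n_1\le n$, and hence $r(H,K_n^{(k)})>N$. The final assertion follows from this and Theorem~\ref{thm:main}\ref{main:i}.
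\end{proof}

To see that the theorem applies to the Fano plane, suppose that a map $\psi$ into $\FF_3$ splits its edge set over a single triple. Then $\psi$ sums to zero on each line. Adding these equations over the three lines through a point $v$ gives $\psi(v)=\sum_x\psi(x)$. So $\psi$ is constant, a contradiction. Hence Theorem~\ref{thm:ramsey} applies with $s=7$.

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
Take $k=2$ and $\Lambda=[p]$. Let $F$ be the symmetric system with vertices $a^+,a^-$ for $a\in[p]$, in which $a^+$ and $a^-$ are joined with label $a$. Thus $F$ is a matching with one edge of each color.

A set $E'$ of edges can be split over $F$ if and only if there is a vertex set $U$ such that
\begin{equation}\label{eq:cut}
\text{some edge of $E'$ has exactly one end in $U$, and all such edges have the same label.}
\end{equation}
Indeed, if $\psi$ splits $E'$ and does not collapse some edge with label $a$, take $U=\psi^{-1}(a^+)$. Conversely, given $U$ and the common label $a$, send $U$ to $a^+$ and all other vertices to $a^-$.

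\smallskip
\noindent\textbf{Case 1: $\chi$ is separable.}
Regard $\chi$ as a symmetric $2$-system, and let $E'$ be a nonempty set of its edges. Let $W$ be the vertex set of a connected component of $E'$ with at least one edge. Separability gives a partition of $W$ into two parts, and either part satisfies~\eqref{eq:cut}. So $\chi$ is $F$-iterated.

By Theorem~\ref{thm:main}\ref{main:i}, for large $N$, a $p$-coloring of $K_N$ without $\chi$ has a set of $N^c$ vertices spanning no copy of $F$. In this set, greedily choose disjoint edges of colors $1,2,\dots$. The process fails at some color, which is then missing once fewer than $2p$ vertices are deleted. Decreasing $c$ absorbs this loss and covers small $N$.

\smallskip
\noindent\textbf{Case 2: $\chi$ is not separable.}
Here $s\ge3$. Let $W$ be a set of at least two vertices of $\chi$ for which the definition of separability fails. Let $H$ be the system on $W$ with one ordered edge for each pair, labeled by its color. It has at most $s$ edges, and no set $U$ satisfies~\eqref{eq:cut} for $E'=E(H)$. So $H$ is not $F$-iterated. For the same reason, the system consisting of two differently labeled edges on one pair is not $F$-iterated.

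Let $G$ be the symmetric system given by Theorem~\ref{thm:main}\ref{main:ii}. It is $H$-free, and each pair carries at most one label. Color each labeled pair by its label, and give all other pairs color $p$. Since $\chi$ does not use color $p$, a copy of $\chi$ would give a copy of $H$ in $G$. Finally, every set of at least $\exp(C\Psi_s(N))$ vertices spans a copy of $F$, and hence sees all $p$ colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
Let $F$ be the directed cycle on $\mathbb Z/(s+1)\mathbb Z$. Suppose that $\psi$ splits over $F$ the edge set of a directed cycle of length between $2$ and $s$. Along each edge, $\psi$ increases by $0$ or $1$, and at least once by $1$. The total increase lies between $1$ and $s$, yet it must be divisible by $s+1$. Hence these cycles are not $F$-iterated.

The digraph given by Theorem~\ref{thm:main}\ref{main:ii} is therefore an oriented graph with no directed cycle of length at most $s$. Every set of at least $\exp(C\Psi_s(N))$ vertices spans a copy of $F$, so it is not acyclic. In particular, Conjecture~\ref{conj:HM} fails for every $H$ containing a directed cycle.

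If $H$ is acyclic, then it is contained in an iterated blow-up of a single arc, since these blow-ups are transitive tournaments. Theorem~\ref{thm:main}\ref{main:i} then gives an independent set of polynomial size in every $H$-free oriented graph.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The exponent $1-1/s$ in Theorem~\ref{thm:main}\ref{main:ii} tends to $1$ as $s$ grows. This is unavoidable, as the following region-growing argument in the style of Seymour~\cite{Sey} shows.

\begin{proposition}\label{prop:lower}
Let $s\ge2$ and $\rho=\lfloor s/2\rfloor$. Every digraph on $N\ge2$ vertices with no directed cycle of length at most $s$ has an acyclic set of size at least $\exp\bigl(\frac14(\log N)^{1-1/\rho}\bigr)$.
\end{proposition}

\begin{proof}
Let $L=(4\log N)^{1/\rho}\ge1$. We show by induction that every induced subdigraph on $m$ vertices has an acyclic set of size at least $m^{1/L}$. This is clear for $m\le1$.

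Let $m\ge2$ and fix a vertex $v$. The out-ball and the in-ball of radius $\rho$ about $v$ share only $v$. By symmetry, we may assume that the out-ball has at most $(m+1)/2\le3m/4$ vertices. Let $B_j$ be the out-ball of radius $j$, and let $\ell_j=\log(m/|B_j|)$. Then $\ell_0\le\log N$ and $\ell_\rho\ge1/4$, so $\ell_j\le L\ell_{j+1}$ for some $j<\rho$. Writing $y=|B_{j+1}|/m$, we get $|B_j|\ge y^Lm$.

No arc goes from $B_j$ to the complement of $B_{j+1}$. Hence the union of an acyclic subset of $B_j$ and an acyclic subset of this complement is acyclic. By induction, its size can be made at least
\[
m^{1/L}\bigl(y+(1-y)^{1/L}\bigr)\ge m^{1/L}.\qedhere
\]
\end{proof}

Thus, for oriented graphs with no directed cycle of length at most $s$, the correct exponent of $\log N$ lies between $1-1/\lfloor s/2\rfloor$ and $1-1/s$. We do not know its exact value, nor the true growth rate for the Fano plane.

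\begin{problem}
Does every oriented graph on $N$ vertices without a directed triangle have an acyclic set of size $\exp((\log N)^{2/3-o(1)})$? If $H$ is the Fano plane, is $r(H,K_n^{(3)})\le\exp((\log n)^{O(1)})$?
\end{problem}

Our construction controls the labeled pairs but places no restriction on the unlabeled ones. For this reason, the proof of Theorem~\ref{thm:EH} needs a color that the forbidden pattern does not use. With two colors, a pattern that omits a color is monochromatic and hence separable. So the construction gives no counterexample to the Erd\H{o}s--Hajnal conjecture on induced subgraphs.

\end{document}
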